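# Elliptic enumeration of totally symmetric, cyclically symmetric, symmetric and descending plane partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schlosser found an elliptic weight for which nonintersecting lattice paths with fixed end points have product generating functions. We prove product formulas for this weight when the end points are free, or are tied cyclically to the starting points. They extend five classical theorems to the elliptic level: the q-TSPP theorem, the Mills–Robbins–Rumsey theorems on cyclically symmetric and on descending plane partitions, and the MacMahon and Bender–Knuth formulas. Setting the nome to zero gives a computer-free proof of the q-TSPP theorem.

## 1. Results

### Previous work

Put $\theta(x;p)=\prod_{k\ge0}(1-p^kx)(1-p^{k+1}/x)$. A plane partition is a finite order ideal of $\mathbb N^3$, where $\mathbb N=\{1,2,\dots\}$. For a cube $(i,j,k)$ let
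$$(U_1,U_2,U_3)=(j+k-2i,\ i+k-2j,\ i+j-2k).$$
Given $u_1u_2u_3=1$, its weight is
$$w(i,j,k)=q^3\prod_{s=1}^3\frac{\theta(u_sq^{U_s-1};p)}{\theta(u_sq^{U_s+1};p)}.\tag{1}$$
Schlosser's weight [S] of the step $(n-1,m)\to(n,m)$ is $\prod_{j=1}^m w(-n,j,0)$, with $u=(b/q,q/a,a/b)$.

Let $Z(n_1,n_2,n_3)$ be the sum of $\prod_{c\in\pi}w(c)$ over plane partitions $\pi$ in an $n_1\times n_2\times n_3$ box. Borodin, Gorin and Rains [BGR, §10] (see also [B]) give the fixed-end-point formula in the symmetric form
$$Z(n_1,n_2,n_3)=\prod_{(i,j,k)\in\text{box}}q\,\frac{\theta(q^{i+j+k-1},\,u_1q^{j+k-i-1},\,u_2q^{i+k-j-1},\,u_3q^{i+j-k-1};p)}{\theta(q^{i+j+k-2},\,u_1q^{j+k-i},\,u_2q^{i+k-j},\,u_3q^{i+j-k};p)},\tag{2}$$
where several arguments denote a product. Schlosser's Theorem 2.1 is the case in which one side equals 1.

In [S, §4.1] Schlosser asks which classical results on classes of plane partitions have elliptic extensions, in particular when the end points of the paths are not fixed. For the following classes, the best previous product formulas I know of in this direction are $q$-formulas.

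- Symmetric plane partitions: the MacMahon and Bender–Knuth conjectures, proved by Andrews, Gordon and Macdonald (see [Br]).
- Cyclically symmetric and descending plane partitions: the Macdonald and Andrews conjectures, proved by Mills, Robbins and Rumsey [MRR].
- Totally symmetric plane partitions: the Andrews–Robbins q-TSPP conjecture. Stembridge [St2] proved the case $q=1$. Koutschan, Kauers and Zeilberger [KKZ] proved the general case, using Okada's reduction [O] and computer certificates of up to 7 gigabytes.

### New results

We extend all of these. Write
$$F(k)=\theta(pq^k;p^3),\qquad G(k)=\theta(q^k;p^3).$$
For an integer triple $\varepsilon$ with sum 0, take (1) with nome $p^3$ and $u=(pq^{\varepsilon_1},pq^{\varepsilon_2},p^{-2}q^{\varepsilon_3})$. It becomes
$$w_\varepsilon(i,j,k)=q\prod_{s=1}^3\frac{F(\varepsilon_s+U_s-1)}{F(\varepsilon_s+U_s+1)}.$$
Let $Z_\varepsilon$ be the corresponding box sum, and put $\rho=(1,0,-1)$.

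**Theorem 1.** Summing over totally symmetric plane partitions $\pi\subseteq[1,n]^3$,
$$T_n:=\sum_\pi\prod_{\substack{(i,j,k)\in\pi\\ i\le j\le k}}w_\rho(i,j,k)=\prod_{1\le i\le j\le k\le n}\frac{G(i+j+k-1)\,F(i+j+k-n-3)}{G(i+j+k-2)\,F(i+j+k-n)}.$$

A *descending plane partition* is a possibly empty shifted array of positive integers, with weakly decreasing rows and strictly decreasing columns, in which the length of each row is less than its first part and at least the first part of the next row. Give a part $r$ that is the $y$th part of its row the weight $\prod_{x=1}^r w_\rho(1,x,y)$.

**Theorem 2.** The generating function of descending plane partitions with parts at most $n$ is
$$D_n=\prod_{1\le k<l\le n}\frac{G(2l+k-1)\,F(-k)\,F(k-1)}{G(l+k-1)\,F(l+k)\,F(l+k-1)}.$$

**Theorem 3.** Let $q=t^3$. Summing over cyclically symmetric plane partitions $\pi\subseteq[1,n]^3$,
$$C_n:=\sum_\pi\prod_{(i,j,k)\in\pi}t\,\frac{F(U_1-1)}{F(U_1+1)}=\prod_{O}\frac{\theta(t^{|O|(1+\operatorname{ht}O)};p^{|O|})}{\theta(t^{|O|\operatorname{ht}O};p^{|O|})}\prod_{i,j,k=1}^n\frac{F(j+k-i-1)}{F(j+k-i)}.$$
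Here $O$ runs over the cyclic orbits in $[1,n]^3$, and $\operatorname{ht}O=i+j+k-2$ for $(i,j,k)\in O$.

**Theorem 4.** Let $w$ be (1) with $u=(q^{-2\xi},q^\xi,q^\xi)$, and let
$$h(z)=\frac{\theta(-q^z;p)}{\theta(q^z;p)}\qquad\text{or}\qquad h(z)=q^{z/2}\frac{\theta(p^{1/2}q^z;p)}{\theta(q^z;p)}.$$
Summing over plane partitions $\pi\subseteq[1,m]\times[1,n]^2$ symmetric in $j$ and $k$,
$$\sum_\pi\prod_{\substack{(i,j,k)\in\pi\\ j<k}}w(i,j,k)\prod_{(i,j,j)\in\pi}\frac{h(\xi+i-j+1)-h(\xi+i-j)}{h(\xi+i-j)-h(\xi+i-j-1)}=\frac{P(\xi+m)}{P(\xi)},$$
where
$$P(y)=\prod_{1\le i\le j\le n}\bigl(h(y)-h(\xi+1-i-j)\bigr)\prod_{1\le i<j\le n}\frac{h(y)+h(\xi+1-i-j)}{h(y)^2-h(j-i)^2}.$$

At $p=0$ we have $F=1$, $G(k)=1-q^k$ and $w_\varepsilon=q$. Theorems 1–3 then become the theorems of [KKZ] and [MRR]. In Theorem 4, put $q^\xi=p^{1/3}$ and let $p\to0$. The first choice of $h$ gives the Bender–Knuth formula, and the second gives MacMahon's formula for symmetric plane partitions, in base $q^{1/2}$.

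The parameters $u_s$ are specialized to suit each symmetry. Classes involving complementation are not treated here.

The only elliptic enumeration we quote is (2). The main step towards Theorem 1 is the identity
$$T_nT_{n-1}D_n^2=Z_\rho(n,n,n)\prod_{k=1}^{n-1}\frac{G(2k)F(-k)}{G(k)F(2k)}.\tag{3}$$
For $p=0$, $q\to1$, $n=3$ it reads $16\cdot5\cdot7^2=980\cdot4$. At $p=0$ our argument deduces the q-TSPP theorem by hand from MacMahon's box formula. I know of no earlier computer-free proof.

## 2. Preliminaries

In Sections 2–5 we may assume, by analytic continuation, that $0<q<1$ and that $p>0$ is small. All generating functions are then positive, so overall signs can be ignored. The determinant of a list of linear forms means the determinant of their coefficient matrix.

**Symbols.** Encode a product $\prod G(k)^{a_k}F(k)^{b_k}$ by its *symbol* $(\sum a_kz^k,\sum b_kz^k)$. Symbols add under multiplication. By (2), $Z_\varepsilon(n_1,n_2,n_3)$ is the product with symbol
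$$\frac{z(1-z^{n_1})(1-z^{n_2})(1-z^{n_3})}{(1-z)^2}\Bigl(-1,\ \sum_{s}z^{\varepsilon_s-n_s}\Bigr).\tag{4}$$
We write $\eta=z^n$.

**Diagrams.** A *diagram* of type $(a,b)$ is a nonempty finite order ideal $\lambda\subset\mathbb N^2$ with $\max x=a$ and $\max y=b$. Its *rim* consists of the cells $(x,y)\in\lambda$ with $(x+1,y+1)\notin\lambda$. The rim is a path from $(1,b)$ to $(a,1)$ with steps $(1,0)$ and $(0,-1)$.

Write $\lambda\succ\lambda'$ if $\lambda'+(1,1)\subseteq\lambda$. Chains for $\succ$ correspond to families of nonintersecting rims. Give the cells arbitrary weights, and let $B_{ab}$ be the generating function of diagrams of type $(a,b)$. By the Lindström–Gessel–Viennot theorem, the minor $\det B_{IJ}$ enumerates the chains whose types have first coordinates $I$ and second coordinates $J$.

**Shells.** We use the shell decomposition familiar from [MRR]. The $r$th shell of a plane partition is its set of cubes with least coordinate $r$, translated by $-(r-1)(1,1,1)$. A shell has three faces, made of the cubes $(x,y,1)$, $(1,x,y)$ and $(y,1,x)$ respectively. They are diagrams of types $(a_1,a_2)$, $(a_2,a_3)$, $(a_3,a_1)$. A sequence of shells comes from a plane partition exactly when it gives a $\succ$-chain in each face.

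Take any cube weights invariant under translation by $(1,1,1)$. Split the weight of each cube on an axis, in any fixed way, among the faces containing it. Let $B^{(s)}$ be the $n_s\times n_{s+1}$ matrix of face $s$, with indices mod 3. By Cauchy–Binet,
$$Z(n_1,n_2,n_3)=\det(I+B^{(2)}B^{(3)}B^{(1)})=\det\begin{pmatrix}I&B^{(1)}&0\\0&I&B^{(2)}\\B^{(3)}&0&I\end{pmatrix}.\tag{5}$$

## 3. Proof of Theorem 2

The map $(i,j,k)\mapsto(k+1,i,j)$ permutes the numbers $\rho_s+U_s$ cyclically. Hence
$$\nu(x,y):=w_\rho(1,x,y)=w_\rho(y+1,1,x)=w_\rho(x+1,y+1,1).\tag{6}$$
The three families of cubes in (6) partition the cubes with least coordinate 1.

Let $M_{ab}$ be the generating function of diagrams of type $(a,b)$ with cell weights $\nu$. Vectors are indexed from 1 and padded with zeros. Define
$$E_b(\gamma,\gamma')=(M^T\gamma)_b+\gamma'_{b+1}-\gamma'_b\qquad(b\ge1).$$

**Lemma 5.** The following hold even for indeterminate $\nu(x,y)$, with cube weights defined by (6). The signs do not depend on $\nu$.

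(a) Let $n_1,n_2\ge1$ and $n_3\ge0$. For $\gamma\in\mathbb C^{n_2}$, $\gamma'\in\mathbb C^{n_3}$, $\gamma''\in\mathbb C^{n_1-1}$, the forms
$$E_b(\gamma,\gamma')\ (b\le n_3),\quad E_b(\gamma',\gamma'')\ (b<n_1),\quad E_b(\gamma'',\gamma)\ (b<n_2),\quad \gamma_1+\gamma_1'+\gamma_1''$$
have determinant $\pm Z_\rho(n_1,n_2,n_3)$.

(b) For $s\in\mathbb C^n$, the forms $s_1$ and $E_b(s,s)$ $(b<n)$ have determinant $\pm D_n$.

*Proof.* (a) Assign the three families in (6) to faces 2, 3, 1 respectively. Extend $M$ to $\hat M=1\oplus M$, with a new index 0 for the empty diagram. Then
$$B^{(2)}=M,\qquad B^{(3)}_{bc}=\sum_{0\le a\le b}\hat M_{a,c-1},\qquad B^{(1)}_{ca}=\sum_{0\le a'<c}\ \sum_{0\le b<a}\hat M_{a'b}.$$
Setting the first two groups of forms to zero eliminates $\gamma',\gamma''$ triangularly, with pivots $-1$:
$$\gamma'_a=\sum_{b=a}^{n_3}(M^T\gamma)_b,\qquad \gamma''_a=\sum_{b=a}^{n_1-1}(M^T\gamma')_b.$$
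With these values, the $a$th entry of $\gamma^T(I+B^{(2)}B^{(3)}B^{(1)})$ is
$$\gamma_a+\gamma'_1+\gamma''_1+\sum_{b<a}(M^T\gamma'')_b.$$
The first entry and the successive differences are the remaining forms. Now apply (5).

(b) View each row of a descending plane partition as the diagram in which $x$ runs up to the $y$th part. We get exactly the $\succ$-chains whose types satisfy $a_1>b_1\ge a_2>b_2\ge\cdots$. Put $\Sigma_{ba}=1$ for $b<a$ and $0$ otherwise. The minor $\det(\Sigma_{b_ia_j})$ is the indicator of this interlacing, so $D_n=\det(I+M\Sigma)$, of size $n$. The $a$th entry of $s^T(I+M\Sigma)$ is $s_a+\sum_{b<a}(M^Ts)_b$. Take differences again. ∎

Let $n\ge1$ and apply (a) to the boxes $(n+1,n,n)$ and $(n+1,n+1,n)$. Replace the variable $\gamma$ by $s=\gamma+\gamma'+\gamma''$. Replace $E_b(\gamma'',\gamma)$ by the sum of the three forms with index $b$, which is $E_b(s,s)$.

Both systems become block triangular. By (b), one block has determinant $\pm D_n$ and $\pm D_{n+1}$ respectively. The other block is the same for both boxes: it consists of $E_b(\gamma,\gamma')$ and $E_b(\gamma',\gamma'')$, $b\le n$, restricted to $s=0$. Therefore
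$$\frac{D_{n+1}}{D_n}=\frac{Z_\rho(n+1,n+1,n)}{Z_\rho(n+1,n,n)}.$$
By (4), this has symbol
$$\frac{(1-\eta)(1-\eta z)}{1-z}\bigl(-\eta z,\ \eta^{-1}+1+z\bigr),$$
which is also the symbol of the factors with $l=n+1$ in Theorem 2. Since $D_1=1$, the theorem follows. ∎

## 4. Proof of Theorem 1

### 4.1 A three-term identity

Put
$$f(k)=q^{-k/6}F(k),\qquad \mu(k)=\frac{f(-2k)}{f(k)},\qquad \tau(k)=q^{-k/2}\frac{G(2k)}{G(k)},\qquad \tau(0)=2.$$
We claim that for $A+B+C=0$,
$$f(B-C)\tau(A)=f(C-A)\mu(-B)+f(A-B)\mu(C).\tag{7}$$

Write $\theta=\theta(\cdot\,;p^3)$ and let $x_1x_2x_3=1$. The function $x\theta(x^2)/\theta(x,x/x_1,x/x_2,x/x_3)$ is invariant under $x\mapsto p^3x$. The residue theorem gives
$$\sum_{\text{cyclic}}x_3\,\theta(x_2/x_3)\,\frac{\theta(x_1^2)}{\theta(x_1)}=0.$$
Put $(x_1,x_2,x_3)=(a,b/p,cp)$, and use $\theta(x/p^3)=-xp^{-3}\theta(x)$ and $\theta(p^3/x)=\theta(x)$. This gives
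$$\theta(pb/c)\frac{\theta(a^2)}{\theta(a)}=a\,\theta(pc/a)\frac{\theta(pb^2)}{\theta(p/b)}+\theta(pa/b)\frac{\theta(p/c^2)}{\theta(pc)}.$$
Setting $(a,b,c)=(q^A,q^B,q^C)$ and multiplying by $q^{(C-A)/3}$ proves (7).

The case $B=0$ says $\tau(k)=\mu(k)+\mu(-k)$. So with $m_k=\mu(-k)/\mu(k)$,
$$\frac{1+m_n}{m_n}=\frac{G(2n)F(-n)}{G(n)F(2n)}=\frac{Z_\rho(n,n,n)}{Z_\rho(n+1,n,n-1)}.\tag{8}$$
The last equality follows from (4): both sides have symbol $(\eta^2-\eta,\ \eta^{-1}-\eta^2)$.

### 4.2 Relations between path matrices

A *shifted diagram* is a nonempty finite order ideal of $\{(x,y):1\le x\le y\}$. If it has $\max x=\ell$ and $\max y=b$, its rim runs from $(1,b)$ to $(\ell,\ell)$. Let $S_{\ell b}$ be the generating function of these shifted diagrams, with cell weights $\nu$.

For the rest of this section all matrices are $n\times n$. Let $(N\gamma)_y=\gamma_{y+1}$ and $\mathbf m=\operatorname{diag}(m_1,\dots,m_n)$. Put
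$$\Delta=I-N,\quad V=I+N,\quad R=\mathbf m\Delta-N,\quad R'=\mathbf m\Delta+I=R+V.$$
Let $J_{\ell k}=1+\operatorname{sgn}(k-\ell)$ and $\Pi=I-N^TN=\operatorname{diag}(1,0,\dots,0)$.

**Lemma 6.** We have
$$\sum_\ell(SR\gamma)_\ell=\gamma_1,\qquad S^TJSR=M^T,\qquad MR'=V^TM^T+\Pi.$$

*Proof.* **Step 1: recursions.** For $\sigma\in\{0,1\}$ consider functions on $x\ge0$, $y\ge1$ that vanish for $y>n$ and satisfy, for $x\ge1$,
$$f(x+y)\Psi(x,y)=f(y-2x+1-\sigma)\Psi(x,y+1)+f(x-2y-1+\sigma)\Psi(x-1,y).\tag{9}$$
Such a function is determined by arbitrary values at $x=0$, as a sum over paths. The two edges into $(x,y)$ carry the coefficients on the right of (9). Each vertex with $x\ge1$, including the ends of a path, carries $1/f(x+y)$.

Let $\sigma=0$. The $\nu$-weight of a diagram of type $(a,b)$ is $\mu(b)f(1-2a)$ times the path weight of its rim. For a shifted diagram the factor is $\mu(b)f(-\ell)$. To see this, note that
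$$\nu(x,y)=\frac{f(x+y-2)f(y-2x)f(x-2y-1)}{f(x+y)f(y-2x+2)f(x-2y+1)}.$$
The claim holds for a single cell. Adding a cell that moves the rim from $(x-1,y-1)$ to $(x,y)$ without changing its ends multiplies the path weight by $\nu(x,y)$. Adding $(1,b)$, $(a,1)$, or a shifted diagonal cell $(\ell,\ell)$ multiplies the claimed expression by
$$\frac{\mu(b)f(b-2)}{\mu(b-1)f(b+1)},\qquad\frac{f(1-2a)f(a-3)}{f(3-2a)f(a+1)},\qquad\frac{f(-\ell)f(-\ell-1)f(2\ell-2)}{f(1-\ell)f(2-\ell)f(2\ell)}$$
respectively. Each equals the value of $\nu$ at the new cell.

Hence, if $\Xi$ solves (9) with $\sigma=0$ and $c_y=f(y)\Xi(0,y)$, then
$$f(1-2a)\Xi(a,1)=(Mc)_a,\qquad f(-\ell)\Xi(\ell,\ell)=(Sc)_\ell.\tag{10}$$
Reflecting a path in $x=y$ and reversing it interchanges the weights for $\sigma=0$ and $\sigma=1$. So if $\Psi$ solves (9) with $\sigma=1$ and $\gamma_y=\Psi(0,y)$, then
$$\mu(b)\Psi(b,1)=(M^T\gamma)_b=\sum_\ell S_{\ell b}\,\mu(-\ell)\Psi(\ell,\ell).\tag{11}$$
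The last expression comes from cutting each path at its unique diagonal point.

**Step 2: passing from $\sigma=1$ to $\sigma=0$.** Suppose that functions $\alpha,\beta,\kappa$ satisfy
$$f(x+y)\alpha(x-y)=f(y-2x)\beta(y)+f(x-2y)\kappa(x).\tag{12}$$
With $\Psi$ as in (11), define $\Xi$ by the first of the equations
$$\begin{aligned}
f(x-2y)\,\Xi(x,y)&=\beta(y)\Psi(x,y)-\alpha(x-y)\Psi(x,y+1),\\
f(y-2x)\,\Xi(x,y)&=\alpha(x-y)\Psi(x-1,y)-\kappa(x)\Psi(x,y),\\
f(x+y)\,\Xi(x,y)&=\beta(y)\Psi(x-1,y)-\kappa(x)\Psi(x,y+1).
\end{aligned}\tag{13}$$
For $x\ge1$ the other two follow from (9) and (12). Add the second equation at $(x,y+1)$ to the first at $(x-1,y)$. The $\alpha$-terms cancel, leaving the right side of the third. Thus $\Xi$ solves (9) with $\sigma=0$, and
$$c_y=\frac{\beta(y)\gamma_y-\alpha(-y)\gamma_{y+1}}{\mu(y)}.$$

**Step 3: two solutions of (12).** Apply (7) with $(A,B,C)=(x-y,y,-x)$. It allows $\alpha=\tau$ and $\beta(k)=\kappa(k)=\mu(-k)$, and then $c=R\gamma$.

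Put $a_\ell=\Psi(\ell,\ell+1)$, so that $a_0=\gamma_1$ and $a_n=0$. The third equation of (13) at $(\ell,\ell)$, with (10), gives $(SR\gamma)_\ell=a_{\ell-1}-a_\ell$. Summing proves the first claim. By (9),
$$\mu(-\ell)\Psi(\ell,\ell)=a_{\ell-1}+a_\ell=(JSR\gamma)_\ell.$$
Now (11) gives the second claim.

Next apply (7) with $(A,B,C)=(y,-x,x-y)$. It allows $\alpha=\mu$, $\beta=\tau$, $\kappa=-\mu$, and then $c=R'\gamma$. The second equation of (13) at $(a,1)$ gives
$$(MR'\gamma)_a=\mu(a-1)\Psi(a-1,1)+\mu(a)\Psi(a,1).$$
By (11) and $\mu(0)\Psi(0,1)=\gamma_1$, this is the third claim. ∎

### 4.3 A determinant for $T_nT_{n-1}$

**Lemma 7.** For $\gamma,\gamma'\in\mathbb C^n$ put $\Theta=V\gamma'-R\gamma$. The $2n$ forms
$$\gamma_1+\gamma_1',\qquad E_b(\gamma,\gamma')\ (b<n),\qquad \Theta_1,\dots,\Theta_n$$
have determinant $\pm T_nT_{n-1}\,m_1\cdots m_n$.

*Proof.* Slice the cubes $i\le j\le k$ of a totally symmetric plane partition according to $i$, and translate as for shells. This is a bijection onto $\succ$-chains of shifted diagrams. So, as in [O], $T_n$ is the sum of all minors of $S$, including the empty one.

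For vectors $\mathbf v_1,\mathbf v_2,\dots$ in an exterior algebra, induction gives
$$(1+\mathbf v_1)\wedge(1+\mathbf v_2)\wedge\cdots=\exp\Bigl(\sum_{i<j}\mathbf v_i\wedge \mathbf v_j\Bigr)\wedge\Bigl(1+\sum_i\mathbf v_i\Bigr).\tag{14}$$
Its top-degree part is the Okada–Stembridge Pfaffian for a sum of maximal minors [O, St1].

Put $\epsilon_k=(-1)^{k-1}$. Apply (14) to $\epsilon_n\mathbf e_n,\dots,\epsilon_1\mathbf e_1$ followed by the rows of $S$, where the $\mathbf e_k$ are the unit vectors. The maximal minors of this list are the minors of $S$, all with sign $+$. With $v_k=\sum_\ell S_{\ell k}$, we obtain the skew matrix on $\{0,\dots,n\}$ given by
$$Q_{0k}=\epsilon_k+v_k,\qquad Q_{bk}=\sum_{\ell,\ell'}\operatorname{sgn}(\ell'-\ell)S_{\ell b}S_{\ell'k}-\epsilon_b\epsilon_k\operatorname{sgn}(k-b)+\epsilon_bv_k-v_b\epsilon_k.$$
For $r\le n$, $T_r$ is its Pfaffian on $\{1,\dots,r\}$ if $r$ is even, and on $\{0,\dots,r\}$ if $r$ is odd.

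By Cayley's identity (see [Kn]), the minor of a skew matrix with rows $0,\dots,n-1$ and columns $1,\dots,n$ equals

- $\pm\operatorname{Pf}(0,\dots,n-1)\operatorname{Pf}(1,\dots,n)$ for $n$ even;
- $\pm\operatorname{Pf}(0,\dots,n)\operatorname{Pf}(1,\dots,n-1)$ for $n$ odd.

In both cases our minor is $\pm T_nT_{n-1}$.

Add $v_b-\epsilon_b$ times row 0 to row $b$. Since $(\epsilon_b\epsilon_kJ_{bk})=\Delta V^{-1}$, the result is row $b$ of $S^TJS-\Delta V^{-1}$. Also $(\epsilon_k)$ is the first row of $V^{-1}$.

Now multiply on the right by $R$, which has determinant $m_1\cdots m_n$. By Lemma 6 the rows become the forms $\gamma_1+\gamma_1'$ and $E_b(\gamma,\gamma')$, evaluated at $\gamma'=V^{-1}R\gamma$. As $\det V=1$, this proves the lemma. ∎

### 4.4 Proof of (3)

Put $\gamma''=-\gamma-\gamma'$, and write
$$E=E(\gamma,\gamma')=M^T\gamma-\Delta\gamma',\qquad E'=E(\gamma',\gamma'')=M^T\gamma'-\Delta\gamma''.$$
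The third relation of Lemma 6 and its transpose give
$$MV=R'^TM^T-\Pi,\qquad MR=-R^TM^T+2\Pi.$$
Directly from the definitions,
$$\Delta^TV=2\Pi-V^T\Delta,\qquad \Delta^TR=R'^T\Delta-\Pi.$$
Together these yield
$$(M-\Delta^T)\Theta=R'^TE'+R^TE-3\Pi(\gamma+\gamma').$$
With $\Theta_0=3(\gamma_1+\gamma_1')$, this says that for $1\le a\le n$,
$$H_a:=(M\Theta)_a+\Theta_{a-1}-\Theta_a=(R'^TE'+R^TE)_a.\tag{15}$$
We compute the determinant $\mathcal D$ of $E_1,\dots,E_{n-1},H_1,\dots,H_n,\Theta_n$ from each side of (15).

**First evaluation.** Modulo $\Theta_n$, the matrix expressing $H_1,\dots,H_n$ in terms of $\Theta_0,\dots,\Theta_{n-1}$ is the transpose of the matrix in Lemma 5(b). So Lemma 7 gives
$$\mathcal D=\pm3D_nT_nT_{n-1}\,m_1\cdots m_n.\tag{16}$$

**Second evaluation.** Temporarily let $\gamma,\gamma',\gamma''\in\mathbb C^n$ be independent, with sum $s$. For two forms $\alpha,\beta$, let $\langle\alpha,\beta\rangle$ be the determinant of
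$$s_1,\qquad E_b(\gamma,\gamma'),\ E_b(\gamma',\gamma''),\ E_b(\gamma'',\gamma)\quad(b<n),\qquad\alpha,\ \beta.$$
This bracket is invariant under cyclic permutation of $\gamma,\gamma',\gamma''$, since 3-cycles are even. As in Section 3, it equals $\pm D_n$ times the determinant of $E_b,E_b'$ $(b<n)$, $\alpha,\beta$ restricted to $s=0$.

The matrices $R'^T$ and $R^T$ are lower triangular, with diagonals $1+m_k$ and $m_k$. Writing $m=m_n$, we get
$$D_n\mathcal D=\pm\bigl\langle(1+m)E_n'+mE_n,\ \gamma_n'-m\gamma_n\bigr\rangle\prod_{k<n}(1+m_k).\tag{17}$$

Put
$$X_0=\langle E_n,\gamma_n\rangle,\qquad X_1=\langle E_n,\gamma_n'\rangle,\qquad X_2=\langle E_n,\gamma_n''\rangle.$$
Their sum is $\langle E_n,s_n\rangle=0$. Lemma 5(a) gives $X_2=\pm Z_\rho(n,n,n)$. Applied to the triple $(\gamma'',\gamma,\gamma')$, it gives $X_0=\pm Z_\rho(n+1,n,n-1)$.

These two signs are opposite. Indeed they do not depend on $\nu$, and for $\nu=0$ we have $E_n=-\gamma_n'$ and hence $X_1=0$. By (8),
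$$X_0:X_1:X_2=-m:-1:1+m.$$
By cyclic invariance, the bracket in (17) is therefore
$$(1+m)(X_0-mX_2)+m(X_1-mX_0)=-3mX_2.$$
Comparing (16) with (17), and using (8), proves (3).

### 4.5 The product

The table lists $(1-z)$ times the symbols of four quantities.

| quantity | $G$-part | $F$-part |
|---|---|---|
| $\frac{Z_\rho(n+1,n+1,n+1)}{Z_\rho(n,n,n)}$ | $-3z\eta+3z(1+z)\eta^2-z(1+z+z^2)\eta^3$ | $(1+z+z^2)\bigl(\frac1{z\eta}-3\eta+(1+z)\eta^2\bigr)$ |
| $D_{n+1}/D_n$ | $-z\eta+z(1+z)\eta^2-z^2\eta^3$ | $\frac1\eta-(1+z+z^2)\eta+z(1+z)\eta^2$ |
| $(1+m_n)/m_n$ | $(1-z)(\eta^2-\eta)$ | $(1-z)(\frac1\eta-\eta^2)$ |
| $T_{n+1}/T_{n-1}$ | $-\eta+(1+z^2)\eta^2-z(1-z+z^2)\eta^3$ | $\frac1{z\eta}-(1+z+z^2)\eta+z(1+z^2)\eta^2$ |

The first three rows come from (4), Section 3 and (8). By (3), the last row is the first, minus twice the second, plus the third.

The product in Theorem 1 has symbol
$$\frac{(1-\eta)(1-\eta z)(1-\eta z^2)}{(1-z)(1-z^2)(1-z^3)}\Bigl(-z(1-z),\ \frac{1-z^3}{\eta}\Bigr).$$
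Its value at $\eta z$ minus its value at $\eta/z$, multiplied by $1-z$, is the last row. The product also agrees with $T_0=1$ and $T_1=Z_\rho(1,1,1)$. Theorem 1 follows by induction. ∎

## 5. Proof of Theorem 3

A cyclic orbit of three cubes has weight $w_0$, and a diagonal cube has weight $d=tF(-1)/F(1)$, with $d^3=w_0(1,1,1)$. In each face, give the cell $(1,1)$ weight $d$, the other cells $(1,y)$ weight 1, and the cells with $x\ge2$ their cube weight $w_0$. The three face matrices are then one matrix $B$, and
$$C_n=\sum_{I\subseteq[1,n]}\det B_{II}=\det(I+B)_{n\times n}.$$

**A Schur complement.** Let $n\ge1$ and $N=n+1$. In the block matrix (5) for the box $(N,N,N)$, take the Schur complement $K$ onto the three last indices of the blocks. It is a $3\times3$ circulant. Restricting to cyclically invariant vectors gives
$$C_{n+1}/C_n=K_{11}+K_{12}+K_{13}.$$
Put $Z_*=Z_0(n,n,n)$. By (5),
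$$Z_*K_{11}=Z_0(N,n,n),\quad Z_*(K_{11}K_{22}-K_{12}K_{21})=Z_0(N,N,n),\quad Z_*\det K=Z_0(N,N,N).$$

These three identities remain true if the cubes $(N,N,1)$, $(1,N,N)$, $(N,1,N)$ receive independent weights. Those weights enter only through the weight $\beta_s$ of the full $N\times N$ diagram in face $s$. Moreover $\beta_s$ occurs only in $K_{s,s+1}$, with coefficient 1.

Extract the coefficient of $\beta_1$ from the second identity. The plane partitions concerned contain the layer $k=1$ and are free in $[1,N]^2\times[2,n]$. Extract the coefficient of $\beta_2\beta_3$ from the third. Here they contain the layers $i=1$ and $j=1$ and are free in $[2,N]^2\times[1,N]$. We obtain
$$Z_*K_{13}=Z_*K_{21}=-dg\,Z_{(1,1,-2)}(N,N,n-1),\qquad Z_*K_{12}=g\,Z_{(-1,-1,2)}(n,n,N),$$
where
$$g=d^{-2}\prod_{j=1}^Nw_0(1,j,1)=t^{3n+1}\frac{F(0)^2F(1)F(-2n-1)}{F(n)^2F(n+1)^2}.$$
By (4), these two box sums divided by $Z_0(N,n,n)$ have symbols
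$$(1-\eta z)\bigl(\eta,\,-2-z^{-1}\bigr)\qquad\text{and}\qquad\bigl(0,\,(1-\eta)^2(1-\eta z)/\eta\bigr)$$
respectively. Hence
$$\frac{C_{n+1}}{C_nK_{11}}=1+t^{3n+1}\frac{F(-n)F(-2n-1)}{F(n)F(2n+1)}-t^{3n+2}\frac{G(n)F(-2n-1)}{G(2n+1)F(n)}.\tag{18}$$
This also holds for $n=0$, with $K_{11}=1$, because $C_1=1+d$.

**Factoring (18).** Put $\varphi(x)=\theta(px^3;p^3)$, $\chi(x)=\theta(x^3;p^3)$ and $\omega=e^{2\pi i/3}$. We claim that
$$\chi(b)\bigl[\varphi(a)\varphi(b)+ab\,\varphi(a^{-1})\varphi(b^{-1})\bigr]-\frac{b^2}{a}\chi(a)\varphi(b)\varphi(b^{-1})=\varphi(1)^2\,\theta(\omega ab,\omega^2ab,b^2/a;p).$$
Both sides are multiplied by $-1/(pa^3)$ under $a\mapsto pa$. At $a=\omega^j/b$ both equal $(1+\omega^j+\omega^{-j})\theta(b^3;p)$. Here we use $\chi(b)\varphi(b)\varphi(b^{-1})=\theta(b^3;p)$ and $\varphi(1)^2\theta(\omega,\omega^2;p)=3$.

A nonzero holomorphic function on $\mathbb C^*$ with this multiplier has three zeros modulo $p^{\mathbb Z}$, with product in $p^{\mathbb Z}$. Our three points have product $b^{-3}$. So the claim holds for generic $b$, and hence for all $b$.

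Take $a=t^n$ and $b=t^{2n+1}$. Then (18) equals
$$\frac{\theta(t^{3n+2};p)}{\theta(t^{3n+1};p)}\cdot\frac{G(3n+1)F(0)^2}{G(2n+1)F(n)F(2n+1)}.$$
The first fraction is the factor of the new diagonal orbit in Theorem 3. By (4), the second fraction times $K_{11}$ has symbol
$$\frac1{1-z}\Bigl(-z\eta(1-\eta)(1-\eta z),\ \ \eta^{-1}-3z\eta+z(1+z)\eta^2\Bigr).$$
Summing geometric series shows that this is the symbol of the other factors gained by the product in Theorem 3 when $n$ becomes $n+1$. Induction completes the proof. ∎

## 6. Proof of Theorem 4

Take $p,q,\xi$ generic. Let $\Lambda=\{z:q^z\in p^{\mathbb Z}\}$, so $\Lambda\cap\mathbb Z=0$. "Elliptic" refers to $\Lambda$. Write $[z]=q^{-z/2}\theta(q^z;p)$, an odd function, and $\delta\phi(s)=\phi(s+\frac12)-\phi(s-\frac12)$.

Either choice of $h$ is odd, with simple poles exactly on $\Lambda$. It is periodic under a sublattice $\Lambda'$ of index 2, and $h(z+L)=-h(z)$ for $L\in\Lambda\setminus\Lambda'$. Fix such an $L$. Below, $\propto$ hides nonzero factors independent of $m$ and of the summation variables.

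**Step 1: summing over the off-diagonal cubes.** Let $\pi_{jk}$ be the number of cubes $(i,j,k)\in\pi$, and put
$$s^A_j=\xi+\pi_{j,j+A}-j+\tfrac{1-A}2\qquad(0\le A<n,\ 1\le j\le n-A).$$
The plane partition inequalities say that $s_j^A>s_j^{A+1}>s_{j+1}^A$, where we compare after subtracting $\xi$. Put $g_0=\delta h$ and
$$g_A(s)=\frac{[2s]}{[s+\frac{3A+1}2][s+\frac{3A-1}2][s-\frac{3A+1}2][s-\frac{3A-1}2]}\qquad(A\ge1).$$
The cube $(i,j,j+A)$ has weight $g_A(z+\frac12)/g_A(z-\frac12)$, where $z=\xi+i-j-A/2$. So the weight of $\pi$ is $\propto\prod_{A,j}g_A(s_j^A)$.

Let $\mathcal V_A$ be the space of even elliptic functions with at most simple poles at $\pm(\frac{3A+3}2+r)$, $0\le r\le n-A-2$, and no other poles. It has dimension $n-A$.

Let $A\le n-2$ and $\phi\in\mathcal V_A$. Then $\delta\phi$ is odd, with at most simple poles at $\pm(\frac{3A}2+1+r)$, $0\le r\le n-A-1$. It vanishes at the half-periods, which are the zeros of $g_{A+1}$. So $\delta\phi/g_{A+1}\in\mathcal V_{A+1}$. As $\delta$ kills only constants, $\delta\mathcal V_A=g_{A+1}\mathcal V_{A+1}$.

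For a basis $1,\phi_1,\phi_2,\dots$ of $\mathcal V_A$, telescoping gives
$$\sum_{s_b>s_b'>s_{b+1}}\det\bigl(\delta\phi_a(s_b')\bigr)=\det\bigl(\phi_a(s_b)-\phi_a(s_{b+1})\bigr).$$
Up to sign, this is the determinant of the whole basis evaluated at the $s_b$. Summing successively over levels $n-1,\dots,1$ therefore leaves a constant times the determinant of a basis of $\mathcal V_0$ at the points $s_b^0$.

Put $h_a(z)=h(z+a-1)+h(z-a+1)$ for $1\le a\le n$. Each $\delta h_a$ is even and has the multipliers of $h$. It therefore vanishes at the two half-periods $s$ with $2s\notin\Lambda'$. These are all the zeros of $g_0$, which has only two poles modulo $\Lambda$. So the functions $\delta h_a/g_0$ lie in $\mathcal V_0$, and their outermost poles show that they form a basis.

With $x=\xi-n$ and $y=\xi+m$, the sum in Theorem 4 is thus
$$\propto\sum_{y>s_1>\dots>s_n>x}\det\bigl(\delta h_a(s_b)\bigr),\qquad s_b\in\xi+\tfrac12+\mathbb Z.\tag{19}$$

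**Step 2: continuation in $y$.** Let $\mathbf h=(h_1,\dots,h_n)$ and $W(s)=\mathbf h(s+\frac12)\wedge\mathbf h(s-\frac12)$. Each coordinate $W_{ab}$ is odd and elliptic. In terms of the Weierstrass functions of $\Lambda$,
$$W_{ab}(s)=\sum_c\Bigl(\alpha_c\bigl(\zeta(s-c)+\zeta(s+c)\bigr)+\beta_c\bigl(\wp(s-c)-\wp(s+c)\bigr)\Bigr),$$
where $c=\frac12,\frac32,\dots,n-\frac12$ and $\sum_c\alpha_c=0$. Hence $W=\delta\Omega$ for the even elliptic function with coordinates
$$\Omega_{ab}(z)=\sum_c\Bigl(\alpha_c\sum_{0<r<c}\bigl(\zeta(z+r)-\zeta(z-r)\bigr)-\beta_c\sum_{|r|<c}\wp(z-r)\Bigr),$$
where $r$ runs over integers.

For complex $y$ define
$$Q(y)=\Omega(y)-\Omega(x)-\mathbf h(y)\wedge\mathbf h(x),\qquad v(y)=\mathbf h(y)-\mathbf h(x).$$
Let $\Phi(y)$ be the top-degree coefficient of $\exp(Q)\wedge(1+v)$. When $y-x$ is a nonnegative integer, telescoping gives
$$Q=\sum_{y>s>s'>x}\delta\mathbf h(s)\wedge\delta\mathbf h(s'),\qquad v=\sum_{y>s>x}\delta\mathbf h(s).\tag{20}$$
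By (14), the sum in (19) is $\Phi(\xi+m)$. The function $\Phi$ is $\Lambda'$-periodic and invariant under $y\mapsto L-y$.

**Step 3: poles and zeros.** We identify the factors of $\Phi$, in the spirit of [Kr].

All poles lie in $\mathbb Z+\Lambda$. At $r+\Lambda$, the pole order of $\Omega_{ab}$ is at most the largest pole order of $W_{ab}$ at a point $c>|r|$. So $Q_{ab}$ has order at most $1_{a>|r|}+1_{b>|r|}$, and $v_a$ has order at most $1_{a>|r|}$. Each index occurs once in each term of $\Phi$. Thus $\Phi$ has a pole of order at most $\max(n-|r|,0)$ there.

Now let $|r|<n$. At $y=x+r$, both $Q$ and $v$ lie in the exterior algebra of a subspace of dimension at most $|r|$. For $r\ge0$ this follows from (20). For $r<0$, use that exchanging $x$ and $y$ negates $Q$ and $v$. At $y=x+r+L$ it suffices to adjoin $\mathbf h(x)$ to that subspace.

In a Taylor expansion, each correction factor supplies exterior degree at most 2. So $\Phi$ vanishes to order at least $\lceil(n-|r|)/2\rceil$ at $x+r$, and at least $\lfloor(n-|r|)/2\rfloor$ at $x+r+L$. The same holds at the images of these points under $y\mapsto L-y$.

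The function $h$ has degree 2 on $\mathbb C/\Lambda'$ and satisfies $h(L-y)=h(y)$. Putting $r=n+1-i-j$, we see that the zeros just listed are exactly the zeros of $P$, with their multiplicities. Also $P$ has a pole of order $n-|r|$ on $r+\Lambda$ for each $|r|<n$.

Hence $\Phi/P$ is entire and $\Lambda'$-periodic, so it is constant. The sum in Theorem 4 is therefore $\propto P(\xi+m)$. It equals 1 for $m=0$, which fixes the constant. ∎
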